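\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{oss}[thm]{Remark}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frm}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}

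\begin{document}
\title[Captivity estimate for nonlinear Cantor sets]{Captivity estimate for nonlinear Cantor sets: arithmetic sums and the measure of the Lagrange spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a nonlinear regular Cantor set of class $C^2$ and let $E\subset\bR$ be a compact Ahlfors regular set, for instance another regular Cantor set. We prove that $K+E$ has positive Lebesgue measure if and only if $\dim K+\dim E>1$. No parameter is excluded and no thickness is assumed. In that range the convolution of the natural measures has a density in $L^p$ for some $p>1$. As applications, almost every real number is a sum of two numbers whose partial quotients are eventually $1$ or $2$, and we characterise the half-lines $(-\infty,t)$ in which the Markov and Lagrange spectra have positive measure. In particular, both spectra have positive measure below $\sqrt{12}$.
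\end{abstract}
\maketitle

\section{Introduction}
Arithmetic sums of dynamically defined Cantor sets govern the unfolding of homoclinic tangencies \cite{PT} and the structure of the Markov and Lagrange spectra \cite{CuFl}. If two such sets $K,E$ have dimensions $d,d'$ with $d+d'<1$, their sum is a null set. If $d+d'>1$, much is known for typical pairs. Marstrand's theorem \cite{Mar} gives $|K+sE|>0$ for almost every $s$, where $|\cdot|$ is Lebesgue measure. Moreira and Yoccoz \cite{MY}, answering a conjecture of Palis, showed that the sum contains an interval for an open and dense set of pairs. Convolutions of the natural measures are absolutely continuous outside small sets of parameters in many families \cite{DGS,ShSo}.

For a \emph{given} pair, the formula $\dim(K+E)=\min\{1,d+d'\}$ holds under mild hypotheses \cite{Mor23,PeSh,HoSh}; see also \cite{Wu}. Positive measure is a finer property. It can be deduced from thickness \cite{Hall,New} or from Fourier decay \cite{BD,SaSt,ARW,BaSa}, but these criteria ask for much more than $d+d'>1$. The standard test case is the set $C(2)$ of numbers in $(0,1)$ whose partial quotients are all $1$ or $2$, which has dimension $0.5312\ldots$ \cite{JP}. To our knowledge it was not known whether $C(2)+C(2)$ has positive measure. The related problem of finding where the Markov spectrum ceases to be a null set is classical, see \cite{Bum,CuFl}. The point where its dimension reaches one was determined in \cite{Mor18,MMPV}.

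The main technical result of this paper (Theorem~\ref{thm:HF}) is a power decay, in $L^1$, for the high-frequency part of the convolution of the natural measures on $K$ and $E$. It holds whenever $d+d'>1$ and $K$ is nonlinear in the sense of \cite{MY,Mor23}. We give two applications. Theorem~\ref{teoA} decides, for every such $K$ and every Ahlfors regular $E$, whether $K+E$ has positive measure, including the critical case $d+d'=1$. Theorem~\ref{teoB} does the same for the initial segments of the Markov and Lagrange spectra. We do not prove that these sets contain intervals.

The proof resembles the captivity argument of Castorrini and Fernando \cite{CaFe}, which has its roots in \cite{Tsu,Fau}. To estimate twisted transfer operators of partially hyperbolic maps, they localise in space and frequency and bound the total weight of the inverse branches that can carry any one frequency. The Cauchy--Schwarz inequality and Plancherel's theorem then turn this bound into decay. We work with the small pieces of $K$. A single piece may have a large Fourier transform at many frequencies, but we show that at each \emph{fixed} frequency the mean square over the inverse branches is as small as for a Salem measure (Lemma~\ref{lem:captivity}). We sum the pieces in $L^1$, where overlaps cost nothing, and use $L^2$ only inside each piece.

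The captivity bound comes from a local limit estimate for the sizes of the pieces. As in \cite{CaFe}, this estimate is derived from a Dolgopyat inequality. On Cantor sets such inequalities are known \cite{Dol,Naud,ARW,BaSa}, and we include a short proof of the form we need. Averaging over slopes in $L^2$ goes back to \cite{Kau,Fal,PeSc}. Passing from typical slopes to a prescribed one through the slopes of small pieces is also the principle of \cite{MY,HoSh}. A spectral gap is used in \cite{ARW2} to smooth prescribed projections of self-similar measures, under a quantitative assumption on the gap. Here any gap suffices.

Section~\ref{sec:setting} states the assumptions and the results. Section~\ref{sec:transfer} contains the transfer operator estimates. Theorem~\ref{thm:HF} is proved in Section~\ref{sec:proof-main}, and Theorems~\ref{teoA} and~\ref{teoB} in Sections~\ref{sec:A} and~\ref{sec:B}. Appendix~\ref{app:CF} verifies the assumptions for continued fractions.

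\section{Setting and main results}\label{sec:setting}

\subsection{Assumptions on the Cantor set}
Let $\cA$ be a finite set with at least two elements, together with a set of allowed transitions $a\to a'$. Let $(I_a)_{a\in\cA}$ be pairwise disjoint compact intervals, and let $f$ be a $C^2$ map defined near their union.

\medskip
\textbf{(A1)} There is $\vartheta\in(0,1)$ such that $|f'|\ge\vartheta^{-1}$ on every $I_a$. If $a\to a'$, then $f(I_a)\supset I_{a'}$. The transition matrix is primitive.
\medskip

The \emph{regular Cantor set} $K$ consists of the points whose forward orbit stays in $\bigcup_aI_a$ and follows allowed transitions. Its Hausdorff dimension $d$ lies in $(0,1)$. Every allowed word $w=w_0\cdots w_n$ defines an inverse branch $\frh_w:I_{w_n}\to I_{w_0}$ of $f^n$ and a cylinder $K_w=\frh_w(K\cap I_{w_n})$. For $x\in K\cap I_a$ let $\cH^n(x)$ be the set of these branches with $w_n=a$. We write
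\[
\varphi_\frh:=\log|\frh'|.
\]
A \emph{past} of $x$ is a sequence $\frh_n\in\cH^n(x)$ with $f\circ\frh_{n+1}=\frh_n$. Along a past,
\begin{equation}\label{eq:past}
\varphi_{\frh_n}'=-\sum_{j=1}^n\Big(\frac{f''}{f'}\circ\frh_j\Big)\,\frh_j',
\end{equation}
and the right side converges uniformly on $I_a$ as $n\to\infty$. We call $K$ \emph{nonlinear} if the following holds.

\medskip
\textbf{(A2)} Some $x\in K$ has two pasts for which the limits of $\varphi_{\frh_n}'(x)$ are different.
\medskip

Such sets are called non essentially affine in \cite{Mor23}. All regular Cantor sets defined by continued fractions are of this kind (Lemma~\ref{lem:CF}). We denote by $\mu$ the $f$-invariant probability measure comparable to the $d$-dimensional Hausdorff measure on $K$; see Section~\ref{sec:facts}.

\subsection{Assumptions on the second set and on the map}
No dynamics is required of the second set $E$, and the sum may be replaced by a more general map $\pi$.

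\medskip
\textbf{(B1)} The compact set $E\subset\bR$ is Ahlfors regular of dimension $d'\in(0,1]$. That is, $E$ is the support of a probability measure $\lambda$ such that
\[
C_E^{-1}t^{d'}\le\lambda([y-t,y+t])\le C_Et^{d'}\qquad(y\in E,\ 0<t\le1).
\]

\textbf{(B2)} The real function $\pi$ is $C^2$ on a closed rectangle containing $(\bigcup_aI_a)\times E$. There its derivatives of orders one and two are bounded by $C_\pi$, and $|\partial_x\pi|,|\partial_y\pi|\ge C_\pi^{-1}$.
\medskip

Every regular Cantor set, linear or not, satisfies \textbf{(B1)}. We study the measure
\[
\frm:=\pi_*(\mu\times\lambda),
\]
which is $\mu*\lambda$ when $\pi(x,y)=x+y$. Positive constants $C,c$ depend only on $f,d',C_E,C_\pi$ unless stated otherwise, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{The Markov and Lagrange spectra}
For a sequence $\alpha=(a_j)_{j\in\bZ}$ of positive integers set
\[
H_j(\alpha)=[a_j;a_{j+1},a_{j+2},\dots]+[0;a_{j-1},a_{j-2},\dots],\qquad \mathsf m(\alpha)=\sup_jH_j(\alpha).
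\]
The Markov spectrum $M$ is the set of finite values of $\mathsf m$. The Lagrange spectrum $L$ is the set of finite values of $\limsup_{j\to+\infty}H_j$. One has $L\subset M$ \cite{CuFl}. Put
\[
\Sigma_t=\{\alpha:\mathsf m(\alpha)\le t\},\qquad K_t=\{[0;a_1,a_2,\dots]:\alpha\in\Sigma_t\},\qquad D(t)=\dim K_t .
\]
Moreira \cite{Mor18} proved that $D$ is continuous and that $L\cap(-\infty,t)$ and $M\cap(-\infty,t)$ both have dimension $\min\{1,2D(t)\}$.

\subsection{Main results}
We use the Fourier transform $\hat\kappa(\xi)=\int e^{-i\xi x}\dd\kappa(x)$. Fix an even Schwartz function $\chi$ such that $\hat\chi=1$ on $[-1,1]$ and $\hat\chi=0$ outside $[-2,2]$. Put $\psi(x)=2\chi(2x)-\chi(x)$ and $\psi_T(x)=T\psi(Tx)$. Then $\hat\psi_T$ is supported in $\{T\le|\xi|\le4T\}$.

\begin{thm}[High-frequency estimate]\label{thm:HF}
Assume \textbf{(A1)}, \textbf{(A2)}, \textbf{(B1)}, \textbf{(B2)} and $d+d'>1$. There is $\sigma>0$, depending only on $f$ and $d'$, such that
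\[
\|\psi_T*\frm\|_{L^1}\le CT^{-\sigma}\qquad\text{for all }T\ge1 .
\]
\end{thm}

\begin{bigthm}[Sums of Cantor sets]\label{teoA}
Assume \textbf{(A1)}, \textbf{(A2)}, \textbf{(B1)} and \textbf{(B2)}.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $d+d'>1$, then $\frm$ has a density in $L^p$ for some $p>1$, and $|\pi(K\times E)|\ge c$.
\item If $d+d'\le1$, then $|\pi(K\times E)|=0$.
\end{enumerate}
In particular, $|K+E|>0$ if and only if $\dim K+\dim E>1$.
\end{bigthm}

\begin{oss}
Condition \textbf{(A2)} cannot be dropped. The set $K$ of numbers in $[0,1]$ with digits $0,1,2$ in base $6$ has $2\dim K>1$, while $K+K$ has dimension $\log5/\log6$. Even for affine sets with rationally independent logarithms of the contraction ratios, the convolution of the natural measures can be singular although $d+d'>1$ \cite{NPS}.
\end{oss}

\begin{cor}\label{cor:ae}
The set $C(2)+C(2)$ has positive Lebesgue measure. Almost every real number is the sum of two irrational numbers whose partial quotients are eventually $1$ or $2$.
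\end{cor}

\begin{bigthm}[Measure of the spectra]\label{teoB}
For every $t\in\bR$,
\[
|L\cap(-\infty,t)|>0\quad\Longleftrightarrow\quad|M\cap(-\infty,t)|>0\quad\Longleftrightarrow\quad D(t)>\tfrac12 .
\]
In particular, $L\cap(-\infty,\sqrt{12})$ has positive Lebesgue measure.
\end{bigthm}

\begin{oss}
The last assertion follows from $C(2)\subset K_{\sqrt{12}}$. By Theorem~\ref{teoB}, the spectra cease to be null at the largest $t$ with $D(t)=\frac12$. The smallest such $t$ is $3.334384\ldots$ \cite{MMPV}. The two values coincide unless $D$ equals $\frac12$ on a whole interval.
\end{oss}

\section{Transfer operators}\label{sec:transfer}
In this section we assume \textbf{(A1)} and \textbf{(A2)}, and the constants do not depend on $E$ or $\pi$.

\subsection{Standard facts}\label{sec:facts}
By \eqref{eq:past} there is $C_1\ge1$ such that every branch $\frh=\frh_w$ of $f^n$ satisfies
\begin{equation}\label{eq:dist}
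|\frh'|\le\vartheta^n,\qquad|\varphi_\frh'|\le C_1,\qquad\diam K_w\asymp|\frh'| .
\end{equation}
We recall the following consequences of the Ruelle--Perron--Frobenius theorem and Bowen's formula \cite{PT,MU}. There is a positive Lipschitz function $h$ on $K$ such that the weights
\[
p_\frh(x):=|\frh'(x)|^d\,\frac{h(\frh x)}{h(x)}\qquad\text{satisfy}\qquad\sum_{\frh\in\cH^n(x)}p_\frh(x)=1 .
\]
The measure $\mu$ is Ahlfors regular of dimension $d$, and for $\frh=\frh_w$,
\begin{equation}\label{eq:conf}
\mu|_{K_w}=\frh_*\big(p_\frh\,\mu|_{I_{w_n}}\big).
\end{equation}
By \eqref{eq:dist}, $p_\frh\asymp|\frh'|^d$, and the functions $\log p_\frh$ are uniformly Lipschitz.

Let $\delta_0=\min\{1,\min_a\diam(K\cap I_a)\}$. For $0<\delta<\delta_0$ let $\cP(\delta)$ be the set of words $w$ such that $\diam K_w\le\delta$ and no proper prefix of $w$ has this property. The corresponding cylinders, called \emph{cells}, partition $K$. They have diameter $\asymp\delta$ and measure $\asymp\delta^d$. Every inverse branch maps a cell into a cell. We put
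\[
\cH_\delta(x):=\{\frh_w:\ w\in\cP(\delta),\ x\in I_{w_n}\},
\]
where $w_n$ is the last letter of $w$.

\begin{lem}[Transversality]\label{lem:trans}
There is $c_0>0$ with the following property. For all large $k$ and all $a\in\cA$ there are two branches $\frh_{a,1},\frh_{a,2}$ of $f^k$ on $I_a$ such that $|\varphi_{\frh_{a,1}}'-\varphi_{\frh_{a,2}}'|\ge c_0$ on $I_a$.
\end{lem}

\begin{proof}
Let $(\frh_n)$ and $(\tilde\frh_n)$ be the pasts of $x$ given by \textbf{(A2)}. For large $n$, we have $|\varphi_{\frh_n}'-\varphi_{\tilde\frh_n}'|\ge c$ on a fixed relative neighbourhood $V$ of $x$. By primitivity, there is $k_1$ such that for every $a$ some branch $\frg$ of $f^{k_1}$ maps $I_a$ into $V$. Now use
\[
\varphi_{\frh_n\circ\frg}'-\varphi_{\tilde\frh_n\circ\frg}'=\frg'\cdot(\varphi_{\frh_n}'-\varphi_{\tilde\frh_n}')\circ\frg .\qedhere
\]
\end{proof}

\subsection{The Dolgopyat inequality}
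For $\nu\in\bR$ define the twisted operator on Lipschitz functions on $K$ by
\[
\cL_\nu^nu(x)=\sum_{\frh\in\cH^n(x)}p_\frh(x)\,e^{i\nu\varphi_\frh(x)}\,u(\frh x).
\]
Write $\|\cdot\|$ for the norm of $L^2(\mu)$. The operator $\cL_0$ preserves $\mu$-integrals and does not increase this norm.

Fix $\ve<\min\{\delta_0,1/C_1\}$. Given $|\nu|\ge1$, put $\delta=\ve/|\nu|$, let $P(x)$ be the cell of $\cP(\delta)$ containing $x$, and set
\[
\Lambda u(x):=\delta\,\Lip\big(u|_{P(x)}\big).
\]
Thus $\Lambda u$ is constant on each cell and bounds the oscillation of $u$ there.

\begin{lem}\label{lem:two}
There is $C_2\ge1$ such that for every large $k$ there is $\tau\in(0,1)$ with the following property. For $|\nu|\ge1$, every Lipschitz $u$, and $v=\cL_\nu^ku$,
\begin{align}
\|\Lambda v\|^2&\le C_2\vartheta^k\|\Lambda u\|^2+C_2\|u\|^2,\label{eq:LY}\\
\|v\|^2&\le(1-\tau)\|u\|^2+\tau C_2\vartheta^k\|\Lambda u\|^2.\label{eq:L2}
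\end{align}
\end{lem}

\begin{proof}
Let $x,y,z$ lie in one cell and let $\frh\in\cH^k(z)$. The function $p_\frh e^{i\nu\varphi_\frh}$ is bounded on this cell by $Cp_\frh(z)$, and its Lipschitz constant there is at most $C|\nu|p_\frh(z)$. Moreover,
\[
|u(\frh x)-u(\frh y)|\le\vartheta^k\frac{|x-y|}{\delta}\Lambda u(\frh z),\qquad|u(\frh y)|\le|u(\frh z)|+\vartheta^k\Lambda u(\frh z).
\]
Since $|\nu|\delta\le1$, summing over $\frh$ gives $\Lambda v\le C\cL_0^k(\vartheta^k\Lambda u+|u|)$. This proves \eqref{eq:LY}.

For \eqref{eq:L2}, put $z_\frh=e^{i\nu\varphi_\frh}\,u\circ\frh$ and consider the variance
\[
V(x):=\sum_{\frh\in\cH^k(x)}p_\frh(x)|z_\frh(x)-v(x)|^2=\cL_0^k|u|^2(x)-|v(x)|^2 .
\]
Then $\int V\dd\mu=\|u\|^2-\|v\|^2$, and $|z_\frh-v|\le A_kV^{1/2}$ with $A_k$ independent of $\nu$ and $u$. Let $x\in K\cap I_a$ and $y\in P(x)$, and put $\Delta_\frh=e^{i\nu(\varphi_\frh(y)-\varphi_\frh(x))}$. Since $|z_\frh(y)-\Delta_\frh z_\frh(x)|=|u(\frh y)-u(\frh x)|$, we have
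\begin{equation}\label{eq:onebranch}
|v(y)-\Delta_\frh v(x)|\le A_k\big(V(x)^{1/2}+V(y)^{1/2}\big)+\sup|\frh'|\,\Lambda u(\frh x).
\end{equation}
For the two branches of Lemma~\ref{lem:trans}, the phases of $\Delta_\frh$ differ by at least $c_0|\nu||x-y|$ and at most $2C_1\ve\le2$. Hence $|\Delta_{\frh_{a,1}}-\Delta_{\frh_{a,2}}|\ge c|x-y|/\delta$. Using \eqref{eq:onebranch} for both branches,
\[
\frac{|x-y|^2}{\delta^2}|v(x)|^2\le CA_k^2\big(V(x)+V(y)\big)+C\sum_{i=1,2}\sup|\frh_{a,i}'|^2\,\Lambda u(\frh_{a,i}x)^2 .
\]
Average over $y\in P(x)$ and then integrate in $x$, both with respect to $\mu$. By Ahlfors regularity, the average of $|x-y|^2/\delta^2$ is at least $c$. By \eqref{eq:conf}, each term of the last sum contributes at most $C\sup|\frh_{a,i}'|^{2-d}\|\Lambda u\|^2\le C\vartheta^k\|\Lambda u\|^2$. Thus
\[
\|v\|^2\le B_k\big(\|u\|^2-\|v\|^2\big)+C\vartheta^k\|\Lambda u\|^2
\]
for some $B_k>0$. This is \eqref{eq:L2} with $\tau=1/(1+B_k)$.
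\end{proof}

\begin{prop}[Dolgopyat inequality]\label{prop:DI}
There is $\gamma>0$ such that, for $|\nu|\ge1$ and $n\ge0$,
\[
\|\cL_\nu^nu\|_\infty\le C|\nu|^{1/2}e^{-\gamma n}\big(\|u\|_\infty+|\nu|^{-1}\Lip u\big).
\]
\end{prop}

\begin{proof}
Fix a large $k$ with $(C_2+\frac12)\vartheta^k\le1/(4C_2)$, and put $N(u)=\|u\|^2+\frac{\tau}{2C_2}\|\Lambda u\|^2$. By Lemma~\ref{lem:two},
\[
N(\cL_\nu^ku)\le\Big(1-\frac\tau2\Big)\|u\|^2+\frac{\tau}{4C_2}\|\Lambda u\|^2\le\Big(1-\frac\tau2\Big)N(u).
\]
Averaging over the cell $P(x)$ gives, for every Lipschitz $u$,
\[
|u(x)|\le\mu(P(x))^{-1/2}(\|u\|+\|\Lambda u\|)\le C|\nu|^{1/2}N(u)^{1/2}.
\]
This proves the claim when $k$ divides $n$. The general case follows because $\cL_\nu$ does not increase the supremum norm.
\end{proof}

\subsection{A local limit estimate}
\begin{prop}\label{prop:LLT}
There is $\eta\in(0,1]$, depending only on $f$, with the following property. Let $F:K\to\bR$ be Lipschitz, $x\in K$ and $0<r<\delta_0$. For every interval $J$ with $|J|\ge r^\eta$,
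\[
\sum_{\frh\in\cH_r(x)}p_\frh(x)\,\mathbf 1_J\big(\varphi_\frh(x)+F(\frh x)\big)\le C_F|J|,
\]
where $C_F$ depends only on $f$ and on an upper bound for $\Lip F$.
\end{prop}

\begin{proof}
In this proof $C$ may depend on the bound for $\Lip F$. We may assume $t:=|J|\le1$. Choose a random past $(\frh_n)$ of $x$ such that $\frh_n=\frh$ with probability $p_\frh(x)$, and put $X_n=\varphi_{\frh_n}(x)+F(\frh_nx)$. By \eqref{eq:dist}, the elements of $\cH_r(x)$ are branches of $f^n$ with $n$ in a finite range $[n_-,n_+]$, where $n_-\ge c_1\log(1/r)-C$ and $c_1>0$ depends only on $f$. Let $U$ be the sum of the laws of $X_n$ over this range. It suffices to prove $U(J)\le Ct$.

The sequence $\varphi_{\frh_n}(x)$ decreases by at least $\log(1/\vartheta)$ at each step, and $F$ has bounded oscillation. Hence every unit interval has $U$-measure at most $C$. Also $\mathbb E\,e^{i\nu X_n}=\cL_\nu^n(e^{i\nu F})(x)$, so Proposition~\ref{prop:DI} gives
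\begin{equation}\label{eq:Uhat}
|\hat U(\nu)|\le C|\nu|^{1/2}r^{c_1\gamma}\qquad(|\nu|\ge1).
\end{equation}
Take a Schwartz function $g\ge\mathbf 1_{[-1,1]}$ with $\hat g$ supported in $[-1,1]$, and let $y_0\in J$. Then
\[
U(J)\le\int g\Big(\frac{y-y_0}{t}\Big)\dd U(y)=\frac{t}{2\pi}\int\hat g(t\nu)\,e^{-i\nu y_0}\,\hat U(-\nu)\,\dd\nu .
\]
Split the last integral by $1=\hat\chi+(1-\hat\chi)$. The first part equals $t\int g_t(y-y_0)\dd U(y)$, where $\hat g_t(\nu)=\hat g(t\nu)\hat\chi(\nu)$. Since $|g_t(y)|\le C/(1+y^2)$ uniformly in $t\le1$, this part is at most $Ct$. The second part involves only $1\le|\nu|\le1/t$, so by \eqref{eq:Uhat} it is at most $Ct\cdot t^{-3/2}r^{c_1\gamma}$. Take $\eta=\min\{1,2c_1\gamma/3\}$.
\end{proof}

\section{Proof of the high-frequency estimate (Theorem \ref{thm:HF})}\label{sec:proof-main}

\subsection*{Road map to the proof}
We cut $K\times E$ into pieces of size $\ell$, on each of which $\pi$ is nearly linear. A piece of $K$ is the image of a small cell under a long inverse branch. The cell determines the shape of the piece, and the branch only changes the slope of the linear map. Section~\ref{sec:loc} carries out this localisation and shows that the slopes are well spread. It does not use $d+d'>1$. Section~\ref{sec:capt} deduces the captivity bound, and Section~\ref{sec:concl} sums the pieces.

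\subsection{Localisation in space}\label{sec:loc}
Let $\rho>0$ be small and fix the scales
\[
r:=\rho^{1/\eta},\qquad\ell:=r\rho .
\]
For $w\in\cP(\rho)$ choose $x_w\in K_w$. Let $\cQ$ be the set of intervals $[j\ell,(j+1)\ell)$, $j\in\bZ$, that meet $E$, and choose $y_Q\in Q\cap E$ for $Q\in\cQ$. By Ahlfors regularity,
\begin{equation}\label{eq:count}
\sum_{w\in\cP(\rho)}\ \sum_{Q\in\cQ}\rho^d\ell^{d'}\le C .
\end{equation}
Applying \eqref{eq:conf} to the cells of $\cP(r)$ gives
\begin{equation}\label{eq:decomp}
\mu=\sum_{w\in\cP(\rho)}\ \sum_{\frh\in\cH_r(x_w)}\frh_*\big(p_\frh\,\mu|_{K_w}\big),\qquad K=\bigcup_{w}\ \bigcup_{\frh\in\cH_r(x_w)}\frh(K_w).
\end{equation}
For given $w$, $Q$ and $\frh\in\cH_r(x_w)$ define
\[
\beta_\frh:=\partial_y\pi(\frh x_w,y_Q),\qquad s_\frh:=\frac{\partial_x\pi}{\partial_y\pi}(\frh x_w,y_Q)\,\frac{\frh'(x_w)}{r}.
\]
We suppress the dependence on $w$ and $Q$. Both numbers have modulus $\asymp1$.

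\begin{lem}\label{lem:lin}
Fix $w$ and $Q$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $\frh\in\cH_r(x_w)$, $x=x_w+\rho X\in K_w$ and $y=y_Q+\ell Y\in Q\cap E$, then
\[
\big|\pi(\frh x,y)-\pi(\frh x_w,y_Q)-\ell\beta_\frh(s_\frh X+Y)\big|\le C\ell\rho .
\]
\item For every interval $J$ with $|J|\ge\rho$,
\[
\sum_{\frh\in\cH_r(x_w):\ s_\frh\in J}p_\frh(x_w)\le C|J| .
\]
In particular, $\sum_{\frh\in\cH_r(x_w)}p_\frh(x_w)\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|X|,|Y|\le1$ and $|\frh''|\le C_1|\frh'|\le Cr$. Thus $\frh x-\frh x_w=\frh'(x_w)\rho X+O(r\rho^2)$. The Taylor remainder of $\pi$ is $O(\ell^2)$, and $\ell\le\rho$. This gives (a).

For (b), put $F=\log|\partial_x\pi/\partial_y\pi|(\cdot,y_Q)$, so that $\Lip F\le C$ and
\[
\log|s_\frh|=\varphi_\frh(x_w)+F(\frh x_w)-\log r .
\]
Since $|s_\frh|\asymp1$, the condition $s_\frh\in J$ confines $\log|s_\frh|$ to at most two intervals of length $C|J|$. Proposition~\ref{prop:LLT} applies because $r^\eta=\rho$.
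\end{proof}

Let $\mu_w$ be the image of $\rho^{-d}\mu|_{K_w}$ under $x\mapsto X$, and let $\lambda_Q$ be the image of $\ell^{-d'}\lambda|_Q$ under $y\mapsto Y$. These measures are supported in $[-1,1]$, and every interval $J$ satisfies
\begin{equation}\label{eq:frost}
\mu_w(J)\le C|J|^d,\qquad\lambda_Q(J)\le C|J|^{d'} .
\end{equation}

\subsection{Captivity}\label{sec:capt}
We use a standard energy bound. If $\kappa(J)\le C|J|^a$ for all intervals $J$, the measure $\kappa$ is supported in $[-1,1]$, and $|g|\le1$, then
\begin{equation}\label{eq:energy}
\int_{|\zeta|\le S}|\widehat{g\kappa}(\zeta)|^2\dd\zeta\le CS\iint e^{-S^2(x-y)^2/4}\dd\kappa(x)\dd\kappa(y)\le CS^{1-a}\qquad(S\ge1).
\end{equation}
The first inequality follows by inserting the weight $e^{1-\zeta^2/S^2}$. Put
\[
R:=\rho^{-1/2},\qquad\Xi:=\{\xi:\ R/C_\pi\le|\xi|\le4C_\pi R\}.
\]

\begin{lem}[Captivity]\label{lem:captivity}
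For small $\rho$, all $w$ and $Q$, and every $\xi\in\Xi$,
\[
\sum_{\frh\in\cH_r(x_w)}p_\frh(x_w)\,|\hat\mu_w(s_\frh\xi)|^2\le CR^{-d}.
\]
\end{lem}

\begin{proof}
All the points $s_\frh\xi$ lie in $[-CR,CR]$. For $j\in\bZ$, the condition $s_\frh\xi\in[j,j+1]$ confines $s_\frh$ to an interval of length $1/|\xi|\ge\rho$. By Lemma~\ref{lem:lin}(b), the branches satisfying it have total weight at most $C/R$. The sum is therefore at most
\[
\frac CR\sum_{|j|\le CR}\ \sup_{[j,j+1]}|\hat\mu_w|^2\le\frac CR\int_{|\zeta|\le CR+1}\big(|\hat\mu_w|^2+|\hat\mu_w'|^2\big)\dd\zeta ,
\]
by the Sobolev inequality on unit intervals. The derivative $\hat\mu_w'$ is the Fourier transform of $-iX\mu_w$. Hence the last integral is at most $CR^{1-d}$, by \eqref{eq:frost} and \eqref{eq:energy}.
\end{proof}

\subsection{Conclusion}\label{sec:concl}
For bounded $T$ the theorem is trivial. For large $T$ choose $\rho$ by
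\[
T=R/\ell=\rho^{-(3/2+1/\eta)} .
\]
By \eqref{eq:decomp}, $\frm$ is the sum over $(w,Q,\frh)$ of the images of $p_\frh\mu|_{K_w}\times\lambda|_Q$ under $(x,y)\mapsto\pi(\frh x,y)$. In each term we make two replacements.

First, we replace $p_\frh$ by the constant $p_\frh(x_w)$. The relative error is $O(\rho)$. Second, we replace $\pi(\frh x,y)$ by the affine expression in Lemma~\ref{lem:lin}(a). Since $\|\psi_T(\cdot-u)-\psi_T\|_{L^1}\le CT|u|$, this changes the convolution with $\psi_T$, in $L^1$, by at most $CT\ell\rho=C/R$ times the mass of the term. The masses have bounded sum, so the total error is at most $C/R$.

Let $\kappa_\frh$ be the image of $\mu_w\times\lambda_Q$ under $(X,Y)\mapsto s_\frh X+Y$. The $L^1$ norm is invariant under translations and rescalings of measures. Therefore
\begin{equation}\label{eq:pieces}
\|\psi_T*\frm\|_{L^1}\le\frac CR+\sum_{w,Q}\rho^d\ell^{d'}\sum_{\frh\in\cH_r(x_w)}p_\frh(x_w)\,\|\psi_{R|\beta_\frh|}*\kappa_\frh\|_{L^1}.
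\end{equation}
The measure $\kappa_\frh$ has mass at most $C$ and is supported in $[-C,C]$. The part of the last norm coming from outside $[-C-1,C+1]$ is at most $C/R$, since $\psi$ is a Schwartz function. Inside this interval we bound the $L^1$ norm by the $L^2$ norm and use Plancherel's theorem:
\[
\|\psi_{R|\beta_\frh|}*\kappa_\frh\|_{L^1}\le\frac CR+C\Big(\int_\Xi|\hat\mu_w(s_\frh\xi)|^2\,|\hat\lambda_Q(\xi)|^2\dd\xi\Big)^{1/2}.
\]
Now apply the Cauchy--Schwarz inequality to the sum over $\frh$, then Lemma~\ref{lem:captivity}, and then \eqref{eq:energy} to $\lambda_Q$. The inner sum in \eqref{eq:pieces} is at most
\[
\frac CR+C\Big(R^{-d}\int_\Xi|\hat\lambda_Q|^2\dd\xi\Big)^{1/2}\le\frac CR+CR^{-(d+d'-1)/2}.
\]
Since $d+d'-1<1$, \eqref{eq:count} gives $\|\psi_T*\frm\|_{L^1}\le CR^{-(d+d'-1)/2}$. This proves Theorem~\ref{thm:HF} with
\[
\sigma=\frac{d+d'-1}{6+4/\eta}. \tag*{\qed}
\]

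\section{Proof of Theorem \ref{teoA}}\label{sec:A}

\subsection{The case \texorpdfstring{$d+d'>1$}{d+d'>1}}
In the sense of distributions, $\frm=\chi*\frm+\sum_{j\ge0}\psi_{2^j}*\frm$. We have $\|\psi_T*\frm\|_\infty\le CT$, so Theorem~\ref{thm:HF} gives
\[
\|\psi_T*\frm\|_{L^p}\le CT^{(p-1-\sigma)/p}.
\]
For $p=1+\sigma/2$ the series converges in $L^p$, and the density of $\frm$ has norm at most $C$. Since $\frm$ is a probability measure on $\pi(K\times E)$, H\"older's inequality gives $|\pi(K\times E)|\ge c$.

\subsection{The case \texorpdfstring{$d+d'\le1$}{d+d'<=1}}
For small $t$, the set $K\times E$ is covered by $Ct^{-d-d'}$ squares of side $t$. This settles the case $d+d'<1$. Assume $d+d'=1$, so that $0<d,d'<1$. Write $A^{(t)}$ for the closed $t$-neighbourhood of a set $A$.

\begin{lem}\label{lem:Bes}
Fix $C_0\ge1$. Consider the pairs $(A,A')$ of nonempty compact subsets of $[-1,1]$ such that, for every $u\in(0,1]$, the set $A$ is covered by at most $C_0u^{-d}$ closed intervals of length $u$, and $A'$ by at most $C_0u^{-d'}$. Then
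\[
\omega(t):=\sup_{(A,A')}\int_{-C_0}^{C_0}\big|(sA+A')^{(t)}\big|\,\dd s\longrightarrow0\qquad\text{as }t\to0 .
\]
\end{lem}

\begin{proof}
For such a pair, $A\times A'$ has finite one-dimensional Hausdorff measure, and both its coordinate projections are null. Hence it is purely unrectifiable. By Besicovitch's projection theorem \cite[Theorem 18.1]{Mat}, almost every orthogonal projection of such a set is null, so $|sA+A'|=0$ for almost every $s$.

The family of pairs is compact in the Hausdorff metric. If the lemma fails, there are $t_j\to0$ and pairs $(A_j,A_j')\to(A,A')$ for which the integrals stay away from zero. But $(sA_j+A_j')^{(t_j)}\subset(sA+A')^{(t_j')}$ for $|s|\le C_0$, with $t_j'\to0$. This contradicts the dominated convergence theorem.
\end{proof}

Use the localisation of Section~\ref{sec:loc}. Let $A_w=(K_w-x_w)/\rho$, and let $A_Q'$ be the closure of $(E\cap Q-y_Q)/\ell$. By Ahlfors regularity these pairs satisfy the hypothesis of Lemma~\ref{lem:Bes}, with $C_0$ independent of $\rho$. Enlarge $C_0$ so that $|s_\frh|+1\le C_0$. By \eqref{eq:decomp} and Lemma~\ref{lem:lin}(a),
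\[
|\pi(K\times E)|\le C\sum_{w,Q}\ \sum_{\frh\in\cH_r(x_w)}\ell\,\big|(s_\frh A_w+A_Q')^{(C\rho)}\big| .
\]
Since $d+d'=1$, we have $\ell=r^d\rho^d\ell^{d'}\le Cp_\frh(x_w)\rho^d\ell^{d'}$. Partition the line into intervals $J$ of length $\rho$. If $s_\frh$ and $s$ both lie in $J$, then
\[
(s_\frh A_w+A_Q')^{(C\rho)}\subset(sA_w+A_Q')^{((C+1)\rho)} .
\]
By Lemma~\ref{lem:lin}(b), the branches with $s_\frh\in J$ have total weight at most $C|J|$. Averaging over $s\in J$, summing over $J$ and using \eqref{eq:count}, we obtain $|\pi(K\times E)|\le C\omega(C\rho)$. Letting $\rho\to0$ completes the proof of Theorem~\ref{teoA}. \qed

\subsection{Proof of Corollary \ref{cor:ae}}
We use the notation $g_u$, $q(u)$ of Appendix~\ref{app:CF}. The first assertion follows from Theorem~\ref{teoA}, Lemma~\ref{lem:CF} and $\dim C(2)>\frac12$.

Let $S$ be the set of sums in the second assertion. It is $\sigma$-compact, hence measurable. Fix $t_0\in\bR$. By Hall's theorem \cite{Hall}, $t_0=n+x_0+y_0$, where $n\in\bZ$ and $x_0,y_0\in(0,1)$ are irrational with all partial quotients at most $4$. The denominators of their convergents grow by a factor at most $5$ at each step. So for every small $t>0$ there are initial words $u,v$ of their expansions with $q(u)^{-2},q(v)^{-2}\in[t,25t]$. By \eqref{eq:gu}, the map
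\[
\pi(x,y)=t^{-1}\big(n+g_u(x)+g_v(y)-t_0\big)
\]
satisfies \textbf{(B2)} on $[0,1]^2$ with an absolute constant, and $|\pi|\le50$ there. Theorem~\ref{teoA}(a), with $K=E=C(2)$, gives
\[
|S\cap[t_0-50t,t_0+50t]|\ge ct .
\]
Thus $\bR\setminus S$ has no density point, and is null. \qed

\section{Proof of Theorem \ref{teoB}}\label{sec:B}
The reduction of the spectra to sums of Cantor sets follows Moreira \cite{Mor18}. We give the details, since we need to preserve measure as well as dimension. Because $L\subset M$, it suffices to prove two implications. We use throughout that $H_j(\alpha)$ is determined, up to an error tending uniformly to zero as $N\to\infty$, by the digits $a_i$ with $|i-j|\le N$.

\subsection{If \texorpdfstring{$D(t)\le\frac12$}{D(t)<=1/2}, then \texorpdfstring{$M\cap(-\infty,t)$}{M below t} is null}
Fix $t'<t$. It is enough to show that $M\cap(-\infty,t']$ is null. Let $\Sigma'$ be the set of sequences all of whose blocks of length $N+1$ occur in $\Sigma_{t'}$. This is a subshift of finite type which contains $\Sigma_{t'}$ and is invariant under reversal. For large $N$ it is contained in $\Sigma_t$.

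Every one-sided sequence of $\Sigma'$ eventually stays in one irreducible component. Take a multiple $n\ge N$ of the period of the component, and use as letters its words of length $n$ that start in a fixed cyclic class. This gives a one-step subshift with primitive transition matrix. The corresponding set of continued fractions is a point or, by Lemma~\ref{lem:CF}, a nonlinear regular Cantor set. It lies in $K_t$, so its dimension is at most $\frac12$. Let $K^1,\dots,K^m$ be the sets obtained in this way.

By compactness, each element of $M\cap(-\infty,t']$ equals $H_0(\alpha)$ for some $\alpha\in\Sigma_{t'}$. Applying the previous paragraph to the future and the past of $\alpha$, we see that this element lies in one of the countably many sets
\[
a_0+g_u(K^i)+g_v(K^j),
\]
where $u,v$ are finite words. Such a set is clearly null if $K^i$ or $K^j$ is a point. Otherwise it is null by Theorem~\ref{teoA}(b).

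\subsection{If \texorpdfstring{$D(t)>\frac12$}{D(t)>1/2}, then \texorpdfstring{$L\cap(-\infty,t)$}{L below t} has positive measure}
For a finite set $B$ of words, let $K(B)$ be the set of numbers in $(0,1)$ whose expansion is a concatenation of words of $B$. Let $\Sigma(B)$ be the compact set of all shifts of two-sided concatenations. Let $B^T$ be the set of reversed words. We use the following approximation result from \cite{Mor18}:

\begin{quote}
If $D(t)>s>0$, there is a finite set $B$ of words, none of which is a prefix of another, such that $\dim K(B)>s$ and $\Sigma(B)\subset\Sigma_{t^*}$ for some $t^*<t$.
\end{quote}
For $t=\sqrt{12}$ the argument below also works directly with $B=\{1,2\}$, since the single value $\sqrt{12}$ has measure zero. Fix $s\in(\frac12,D(t))$ and such a set $B$. We may take $t^*=\max_{\Sigma(B)}H_0$.

\emph{Step 1: removing the maximum.} Only finitely many sequences of $\Sigma(B)$ satisfy $H_0=t^*$. Indeed, fix the word of $B$ that covers position $0$, and the place of that position in the word. Then the right and left tails vary independently, and $H_0$ is the sum of an injective function of each. So the maximum under this constraint is attained only once. Call the maximising sequences $\alpha^1,\dots,\alpha^m$.

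Choose $s<s'<\dim K(B)$. The concatenations $u$ of $k$ words of $B$ give a cover of $K(B)$ by intervals of length at most $q(u)^{-2}$. Hence $\sum_uq(u)^{-2s'}\ge1$ for large $k$. Since $q(u)\ge2^{(k-1)/2}$, the sum $\sum_uq(u)^{-2s}$ grows exponentially in $k$. These words have length $O(k)$, so for some $n=O(k)$ the words of length $n$ alone give an exponentially large sum.

Discard those which occur in some $\alpha^i$ starting at one of the positions $1,\dots,n$. There are at most $mn$ of them, and each contributes at most $1$. For large $k$ we are left with a set $B_1$ of words of length $n$ such that
\[
\sum_{u\in B_1}\big(2q(u)\big)^{-2s}\ge1 .
\]
Reversal does not change $q(u)$. By \eqref{eq:gu} and Bowen's formula, $K(B_1)$ and $K(B_1^T)$ both have dimension at least $s$. They are nonlinear regular Cantor sets by Lemma~\ref{lem:CF}. Moreover, $\Sigma(B_1)\subset\Sigma(B)$ contains no $\alpha^i$, so
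\[
t_1:=\max_{\Sigma(B_1)}H_0<t^* .
\]

\emph{Step 2: a set of Markov values of positive measure.} Fix $t_2\in(t_1,t^*)$. Let $z$ be a block of $\alpha^1$ around position $0$ which is a concatenation of words of $B$. Take it so long that $H_0>t_2$ for every sequence agreeing with $\alpha^1$ on this block. For $(x,y)\in K(B_1)\times K(B_1^T)$ define
\[
\alpha(x,y)=\cdots u_{-2}\,u_{-1}\,z\,u_1\,u_2\cdots\qquad(u_i\in B_1),
\]
where $z$ keeps its position, $u_1u_2\cdots$ is the expansion of $x$, and the part to the left of $z$, read backwards, is the expansion of $y$. This sequence lies in $\Sigma(B)$, so its Markov value is in $(t_2,t^*]$.

There is $N$ such that $H_j(\alpha(x,y))<t_2$ for all $|j|>N$ and all $x,y$. Hence the finitely many closed sets
\[
\{(x,y):\ \mathsf m(\alpha(x,y))=H_j(\alpha(x,y))\},\qquad|j|\le N,
\]
cover $K(B_1)\times K(B_1^T)$. One of them has nonempty relative interior, so it contains a product of two cylinders. Take the cylinders so long that position $j$ lies among the digits they and $z$ prescribe. On this product the Markov values form a set
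\[
Z=a+g_u(K(B_1))+g_v(K(B_1^T)),
\]
for an integer $a$ and finite words $u,v$. Since $2s>1$, Theorem~\ref{teoA}(a) gives $|Z|>0$.

\emph{Step 3: these are Lagrange values.} Given $\alpha=\alpha(x,y)$, form a sequence whose right half is the concatenation of the words $u_{-k}\cdots u_{-1}\,z\,u_1\cdots u_k$ for $k=1,2,\dots$. Every accumulation point of its forward shifts is a shift of $\alpha$ or lies in $\Sigma(B_1)$, and all shifts of $\alpha$ occur. Since $\mathsf m(\alpha)>t_1$, the upper limit of $H_j$ along the new sequence is $\mathsf m(\alpha)$. Thus $Z\subset L\cap(-\infty,t^*]$, which completes the proof. \qed

\appendix
\section{Nonlinearity in the case of continued fractions}\label{app:CF}
For a word $u=a_1\cdots a_n$ of positive integers put $g_u(x)=[0;a_1,\dots,a_{n-1},a_n+x]$, and let $q(u)$ be the denominator of $g_u(0)$. For the empty word, $g_u$ is the identity. With $\theta(u)=[0;a_n,\dots,a_1]\in(0,1]$, the classical formulas for convergents give
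\begin{equation}\label{eq:gu}
|g_u'(x)|=\frac{1}{q(u)^2(1+\theta(u)x)^2},\qquad(\log|g_u'|)'(x)=-\frac{2\theta(u)}{1+\theta(u)x}\qquad(x\in[0,1]).
\end{equation}

\begin{lem}\label{lem:CF}
Let $\cA$ be a finite set of at least two words of the same length $n$, with a primitive transition matrix. Let $K$ be the set of numbers in $(0,1)$ whose expansion is an allowed concatenation of these words. Then $K$ satisfies \textbf{(A1)} and \textbf{(A2)}.
\end{lem}

\begin{proof}
Let $I_a$ be the convex hull of the points of $K$ whose expansion begins with the word $a$. Its endpoints are irrational, so it lies in the open interval $g_a((0,1))$. These open intervals are pairwise disjoint. Put $f=g_a^{-1}$ on $I_a$. If $a\to a'$, then $f(I_a)\supset I_{a'}$. The interval $f(I_a)$ is a compact subset of $(0,1)$, so \eqref{eq:gu} gives $\inf_{I_a}|f'|>1$. This proves \textbf{(A1)}.

By primitivity, any $x\in K$ has two different pasts. They correspond to different digit sequences $\cdots a_{-2}a_{-1}$, and hence to different numbers $\theta=[0;a_{-1},a_{-2},\dots]$. By \eqref{eq:gu}, the limit of $\varphi_{\frh_k}'(x)$ along a past is $-2\theta/(1+\theta x)$, which is an injective function of $\theta$. This proves \textbf{(A2)}.
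\end{proof}

\end{document}
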